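# The Levi problem and the union problem fail for Stein threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a locally Stein domain in a normal Stein threefold that is not Stein. This settles the last open dimension of the Levi problem for Stein spaces and disproves a conjecture of Colţoiu. We also answer the union problem for Stein spaces negatively in every dimension at least three, even for spaces with a single singular point.

## 1. Introduction

An open subset $D$ of a complex space $X$ is *locally Stein* if every point of $X$ has a neighbourhood $U$ with $U\cap D$ Stein. For a Stein space $X$ there are two classical questions [S2, FN, Co].

* **Levi problem.** Is every locally Stein open subset of $X$ Stein?
* **Union problem.** Is every increasing union of Stein open subsets of $X$ Stein?

Both answers are positive when $X$ is smooth [DG].

**Previous results.** Andreotti and Narasimhan [AN] solved the Levi problem positively for isolated singularities and in dimension two. Colţoiu and Diederich [CD] did so for complements of hypersurfaces in dimension three. Kusakabe and Ohsawa [KO], building on Preda [Pr], recently found counterexamples in all dimensions at least four. They also found a locally Stein, non-Stein, infinitely sheeted Riemann domain over a Stein threefold. For open subsets this left only dimension three, where Colţoiu conjectured a positive answer [Co, Conjecture 1].

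Fornæss [F1] showed that an abstract increasing union of Stein manifolds need not be Stein, and [KO] gives a holomorphically separable example. No example inside a Stein space was known in any dimension [KO, §1]. In a Stein surface, such unions have the disc property [CT].

**Theorem A.** *There are a normal Stein space $X$ of dimension three and a connected open set $D\Subset X$, contained in $X_{\rm reg}$, such that $D$ is locally Stein in $X$ and is an increasing union of Stein open sets, but $D$ is not Stein.*

**Theorem B.** *For every $n\ge3$ there are a normal Stein space $X$ of dimension $n$ with exactly one singular point and a connected open set $D\Subset X$, contained in $X_{\rm reg}$, that is an increasing union of Stein open sets but is not Stein. Moreover, $D$ is biholomorphic to an open subset of a projective manifold.*

Thus the Levi problem has a positive answer exactly in dimensions at most two. The union problem remains open only in dimension two, which we do not treat.

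**The idea** is related to Ivashkovich's comparison of the discrete and continuous continuity principles [Iv]. His Example 4.1 shows that smoothing a node can attach to a curve a second branch whose boundary is uncontrolled. We arrange a similar effect at infinitely many scales along a domain that spirals into the singular locus. At each scale, nodes cut off a compact set that obeys the maximum principle and has its boundary in one fixed compact set. These sets escape to infinity, so the discrete continuity principle fails. Yet every truncation of the spiral is Stein.

Accumulating degenerate fibres also occur in Fornæss's ramified domain [F2]. The spiral is modelled on the Green functions of Kato surfaces [DO].

## 2. Tools

We write psh for plurisubharmonic and use the following results.

* A complex space with a continuous exhaustion that is strictly psh off a compact set is holomorphically convex. It is Stein if the exhaustion is strictly psh everywhere [Na].
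* A connected compact curve with negative definite intersection matrix in a smooth surface can be contracted to a point [Gr].
* A holomorphic map $p:U\to V$ is *1-convex* if there is a smooth $\varphi:U\to\mathbb R$, strictly psh on some set $\{\varphi>a_0\}$, such that $p$ is proper on every set $\{\varphi\le a\}$. In that case every point of $V$ has a neighbourhood with holomorphically convex preimage [KS].
* A Stein subvariety of a complex space has a Stein neighbourhood [S1].

Our first lemma is a discrete continuity principle; compare [Iv, Propositions 2.1 and 2.2].

**Lemma 1.** *Let $K$ and $Y_k$, $k\in\mathbb N$, be compact subsets of a Stein manifold $V$. Suppose that every $q\in Y_k\setminus K$ satisfies one of the following conditions:*

*(a) $Y_k$ contains a germ of a complex curve through $q$;*

*(b) on some smooth complex surface germ through $q$ there is a psh function $\Psi$ with $q\in\{\Psi\ge0\}\subset Y_k$.*

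*Then $\bigcup Y_k\Subset V$.*

*Proof.* Let $\varphi$ be a smooth strictly psh exhaustion. Suppose $\varphi|_{Y_k}$ is maximal at $q\notin K$. Case (a) contradicts the maximum principle. In case (b), the zero set of the Levi polynomial of $\varphi$ on the surface contains a curve germ on which $\varphi>\varphi(q)$ off $q$. Then $\Psi<0$ on the punctured curve, contradicting the sub-mean value inequality at $q$. Hence $Y_k\subset\{\varphi\le\max_K\varphi\}$. ∎

**Lemma 2.** *Let $Y$ be the holomorphic hull of a compact set $K$ in a Stein manifold. Let $P\subset Y$ be compact and nonempty, and let $\psi$ be continuous and psh near $P$. Then $\max_P\psi$ is attained on $\partial_YP\cup(P\cap K)$.*

*Proof.* Suppose not. Add a small strictly psh function and regularize [Ri]. This gives a smooth strictly psh function with a local maximum on $Y$ at some $q\notin K$. The exponential of its Levi polynomial peaks locally on $Y$ at $q$. This contradicts Rossi's local maximum modulus principle [Ro]. ∎

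The hypothesis of the next lemma is a form of the stable hull property of [BF].

**Lemma 3.** *Let $V$ be an increasing union of Stein manifolds $V_n$. Suppose that for each compact $K\subset V$ there is $N$ with $\widehat K_{V_n}\subset V_N$ for all $n\ge N$. Then $V$ is Stein.*

*Proof.* By the Oka–Weil theorem, functions in $\mathcal O(V_N)$ are uniform limits on $\widehat K_{V_n}$ of functions in $\mathcal O(V_n)$. Hence $\widehat K_{V_n}=\widehat K_{V_N}$. So $V$ is exhausted by compact sets $K_j$, each of which is $\mathcal O(V_n)$-convex for all large $n$.

Successive Oka–Weil approximation on $K_j,K_{j+1},\dots$ shows that functions holomorphic near $K_j$ are uniform limits on $K_j$ of functions in $\mathcal O(V)$. As this holds for every $j$, each $K_j$ is $\mathcal O(V)$-convex and $\mathcal O(V)$ separates points. ∎

## 3. The space and the domain of Theorem A

### 3.1. Gluing

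Put $J(\zeta)=(\zeta-\zeta^{-1})/2$. Its critical values are $\pm i$. So $\{|J|<1\}$ consists of two discs around $\pm1$, each with coordinate $J$. Likewise $\{|J|>1\}$ consists of two discs around $0,\infty$, each with coordinate $1/J$.

Fix a small $\delta>0$. Each of the following six pieces carries, besides the displayed variables, parameters $w$ and $b$ with
$$|w|<\delta,\qquad b\in\Delta=\{|b|<1/10\}.$$
Set $\varepsilon=e^{-13}w^2$, and define
$$
\begin{aligned}
A&=\{\zeta:\tfrac12<|T|<2\}, &&T=J(\zeta),\\
N^\pm&=\{(u,S):|u|,|S|<1,\ uS=b\mp\varepsilon\},\\
B&=\{\eta:\tfrac12<|S|<2\}/(\eta,w)\sim(-\eta,-w), &&S=J(\eta^2),\\
L^\pm&=\{(s,t):|s|,|t|<1,\ st=w^3\}/(s,w)\sim(-s,-w).
\end{aligned}
$$
Glue the ends of the necks $N^\pm,L^\pm$ to collars of $A$ and $B$ as follows.

1. Glue $\{|u|>1/2\}$ in $N^+$, resp. $N^-$, to the component of $\{|T|>1\}\subset A$ around $\zeta=0$, resp. $\infty$, by $u=1/T$.
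2. Glue $\{|S|>1/2\}$ in $N^+$, resp. $N^-$, to the component of $\{|S|<1\}\subset B$ around $\eta=1$, resp. $i$, preserving $S$.
3. Glue $\{|s|^2>1/2\}$ in $L^+$, resp. $L^-$, to the component of $\{|S|>1\}\subset B$ around $\eta=0$, resp. $\infty$, by a branch $s=S^{-1/2}$. This branch is odd in $\eta$.
4. Glue $\{|t|>1/2\}$ in $L^\pm$ into the component of $\{|T|<1\}\subset A$ around $\zeta=\pm1$, by $T=t$ and $w_A=w_L^2$.

All gluings preserve $b$, and the first three preserve $w$. The fourth is an open embedding because $(t,w^2,b)$ are coordinates on that end of the quotient $L^\pm$.

The collars are disjoint and the graphs of the identifications are closed. We therefore obtain a Hausdorff normal threefold $M$ with a holomorphic function $b:M\to\Delta$. It is smooth off $E=\{w=0\}$. Each fibre $M_b$ is a connected noncompact normal surface. The map $E\to\Delta$ is proper, and its fibres $E_b$ are connected curves.

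### 3.2. Contraction

**Proposition 4.** *There is a proper holomorphic map $\pi$ from a neighbourhood of $E$ onto a normal Stein threefold $X$ that collapses each $E_b$ to a point and is biholomorphic elsewhere. The function $b$ descends to $X$.*

*Proof. Step 1: $E_b$ is contractible in $M_b$.* Form the infinite cyclic cover of $M$ from copies of the six pieces indexed by $j\in\mathbb Z$, with gluing 4 joining copy $j$ to copy $j+1$. The parameter $w_m$ of copy $m$ extends holomorphically to the copies $j<m$ as $w_j^{2^{m-j}}$.

Resolve $M_b$ so that the preimage of $E_b$ has simple normal crossings, and pull back the cover. The cover becomes trivial over $E_b$ once the two nodes in $L^\pm$ are separated. Hence every component $C$ of this preimage lifts to compact curves $\hat C$. For large $m$ put
$$\alpha_{\hat C}=2^{-m}\operatorname{ord}_{\hat C}w_m>0 .$$
Principal divisors have degree zero on compact curves, so $\sum_{\hat C'}\alpha_{\hat C'}\,\hat C'\cdot\hat C=0$. A generator of the deck group multiplies $\alpha$ by $2$.

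For a crossing $e$ of $C$ and $C'$, let $q_e=\alpha_{\hat C'}/\alpha_{\hat C}$, computed at any lift of $e$. The relation above gives, for real $x_C$,
$$\Big(\sum x_CC\Big)^2=-\sum_e\big(q_e^{1/2}x_C-q_e^{-1/2}x_{C'}\big)^2 .$$
If this vanishes, the periodic lift of $x$ is proportional to $\alpha$, so $x=0$. The intersection matrix is therefore negative definite, and Grauert's criterion applies.

*Step 2: every irreducible compact curve $\Gamma\subset M$ lies in $E$.* Suppose not. On the normalization of $\Gamma$, the function $h=-\log|w|$ is positive and superharmonic, and is locally defined up to a constant factor. So $dd^c(-\log h)$ is an exact positive measure, and it vanishes. Hence $\Gamma\cap E=\emptyset$. Both $h$ and $\log h$ are then harmonic, so $w$ is locally constant on $\Gamma$. So is $b$.

The necks contain no compact curve. Thus $\Gamma$ contains a whole connected curve $\{w,b\text{ constant}\}$ of $A$ or of $B$. From $A$ it continues into $B$, because at least one of $b\mp\varepsilon$ is nonzero and the corresponding neck is an annulus. From $B$ it continues through $L^\pm$ into $A$, with $w$ replaced by $w^2$. Iterating, we find that $\Gamma$ accumulates on $E$, a contradiction.

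*Step 3: simultaneous contraction.* Fix $b_*\in\Delta$. By Step 1 there is a smooth function $\varphi\ge0$ near $E_{b_*}$ in $M_{b_*}$ that vanishes exactly on $E_{b_*}$, is strictly psh elsewhere, and has $\{\varphi\le4\}$ compact. Extend it smoothly into $M$ and add a large multiple of $|b-b_*|^2$. It is then strictly psh near $M_{b_*}\cap\{1\le\varphi\le3\}$.

Over a small disc around $b_*$, the function $1/(3-\varphi)$ makes $b$ a 1-convex map on a neighbourhood of $E$. After shrinking the disc, this neighbourhood is holomorphically convex. By Step 2, its Remmert reduction collapses exactly the curves $E_b$.

These local reductions are canonical, so they glue to a normal space. In that space the image of $E$ is a closed curve mapped bijectively onto $\Delta$ by $b$, and hence is Stein. Take for $X$ a Stein neighbourhood of this curve. ∎

### 3.3. The domain

Identify $X\setminus\pi(E)$ with its preimage in $M$. Choose a Stein open set $X'\Subset X$ containing $\pi(E\cap\{|b|\le e^{-3}\})$. Define
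$$\Omega=\Big\{-\log|w|\in\bigcup_j\big(2^j,\tfrac32 2^j\big)\Big\}\subset M\setminus E,\qquad D=\Omega\cap X'.$$
This condition is compatible with $w\mapsto w^2$.

Let $A_j,N_j,B_j,L_j$ be the parts of the pieces where $-\log|w|\in(2^j,\frac322^j)$; here $N_j$ and $L_j$ include both signs. Together they form *level $j$*. They overlap in the order
$$\cdots,\ L_{j-1},\ A_j,\ N_j,\ B_j,\ L_j,\ A_{j+1},\ \cdots$$
Taking $\delta$ small ensures that only large $j$ occur.

The formula $H=-2^{-j}\log|w|$ on level $j$ defines a pluriharmonic function $H:\Omega\to(1,\frac32)$. Put
$$W_j=2^jH,\qquad\beta=\log|b|,\qquad U_k=\bigcup_{j<k}(A_j\cup N_j\cup B_j\cup L_j).$$
We extend $T$ to $L_{j-1}$ as $t$ and to $N_j$ as $1/u$. This also extends $\zeta$, with values in $\mathbb P^1$. The function $S$ is holomorphic on $N_j\cup B_j\cup L_j$, with $S=s^{-2}$ on $L_j$.

Let $\varphi'\ge0$ be a smooth strictly psh exhaustion of $X'$, and set
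$$\rho=\varphi'+\frac1{H-1}+\frac1{3/2-H}.$$
This function is strictly psh on $D$. Each of its sublevel sets meets each $U_k$ in a relatively compact subset of $D$.

**Proposition 5.** *The sets $D_k=D\cap(U_k\cup A_k\cup N_k)$ are Stein and increase to $D$.*

*Proof.* The boundary of $D_k$ in $D$ is approached only from $N_k$, with $|S|\to1$. On $N_k$ consider the psh function $\max\{0,(1-|S|)^{-1}-2\}$. It vanishes on $A_k\cap N_k$, where $|S|<1/4$, so it extends by zero to $D_k$. Adding $\rho$ gives a strictly psh exhaustion. ∎

## 4. An almost pluriharmonic function

Let $Z\subset\Omega$ be the union of $\{b=0\}$ and the closure of
$$\bigcup_j\{q\in N_j:\beta\le-\tfrac32W_j\}.$$
On $N_j\setminus Z$ we have $|\varepsilon/b|\le e^{-W_j/2}$.

Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define $G$ on $\Omega\setminus Z$ by
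$$
2^{-j}G=\begin{cases}
\log|T/(bw^2)|&\text{on }A_j,\\
\log|T/(bw^2)|+\chi(|u|)\log|1\mp\varepsilon/b|&\text{on }N_j^\pm,\\
\log|S/(b^2w^2)|&\text{on }B_j\cup L_j.
\end{cases}
$$
These formulas agree on overlaps. Indeed, $S=(b\mp\varepsilon)T$ on $N_j^\pm$, and $S/(b^2w^2)=(t/(bw^4))^2$ on $L_j$. The definition gives
$$G\ge4^j\ \text{ on level }j,\qquad G\le2^j(1-2\beta+2W_j)\ \text{ on }A_j\cup N_j\cup B_j.\tag{1}$$
On $L_j$ we have $G\le 2^j(8W_j-2\beta)$. Put
$$\Theta=\frac1G+H^2-\frac1\beta,\qquad\text{so that }0<\Theta<4.$$

**Lemma 6.** *For small $\delta$, both $\Theta+G$ and $\Theta-G$ are psh on $\Omega\setminus Z$.*

*Proof.* Outside the zones $N_j\cap\{\frac14\le|u|\le\frac12\}$, the functions $G,H,\beta$ are pluriharmonic and $\Theta$ is a convex function of them.

In such a zone use local coordinates $z=(\log u,\log b,\log w)$. There
$$G=-2^j\operatorname{Re}(z_1+z_2+2z_3)+O(2^je^{-2^{j-1}})$$
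in the $C^2$ norm, while $\beta=\operatorname{Re}z_2$ and $H=-2^{-j}\operatorname{Re}z_3$. Off $Z$ we also have $|\beta|=O(2^j)$ and $G=O(4^j)$. Hence, for an absolute constant $c>0$,
$$2G^{-3}|\partial G|^2+2|\partial H|^2+2|\beta|^{-3}|\partial\beta|^2\ge c\,16^{-j}|dz|^2 .$$
The Levi form of $\Theta\pm G$ differs from the left side by $(\pm1-G^{-2})$ times the Levi form of $G$. This difference is $O(2^je^{-2^{j-1}})|dz|^2$, which is negligible for large $j$. ∎

For large $k$ and a real constant $\nu$ with $|\nu|\le5\cdot2^{-k}$, define on $\Omega\setminus Z$
$$\Phi^\pm=(1+\nu)2^{-k}(G\pm\Theta)+(2+\nu)\beta-2\nu W_k+13.\tag{2}$$
By Lemma 6, $\Phi^+$ and $-\Phi^-$ are psh. Moreover,
$$\Phi^\pm<0\quad\text{near every point of }Z\cap U_k.\tag{3}$$
To see this, let $j<k$. On $A_j\cup N_j\cup B_j$, (1) gives $\Phi^\pm\le\beta+W_j+33$. This is negative when $\beta<-\frac54W_j$, because $j$ is large. On the rest of $L_j$ the set $Z$ is $\{b=0\}$. There the total coefficient of $\beta$ in (2) is at least $1$, so $\Phi^\pm\to-\infty$ as $b\to0$.

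Let $\varepsilon_k$ be the function $\varepsilon$ of level $k$, extended to $L_{k-1}$ as $e^{-13}w^4$. On $L_{k-1}\cup A_k$ set
$$f=bT/\varepsilon_k,\qquad F=f+\tfrac12(\zeta+\zeta^{-1}).$$
On this set $2^{-k}G=\log|T|-\beta+2W_k$, so
$$\Phi^\pm=\log|f|+\nu\log|T|\pm(1+\nu)2^{-k}\Theta.\tag{4}$$
Since $(F-f)^2=T^2+1$, we have $|F-f|<2$ on $L_{k-1}$. The function $F$ extends holomorphically across both necks $N_k^\pm$, including their nodes:
$$F=S/\varepsilon_k+\zeta^{\pm1},\qquad|\zeta^{\pm1}|<1\quad\text{on }N_k^\pm.\tag{5}$$

We shall use two cross-sections of $L_{k-1}$,
$$\Lambda_k=\{|t|=\tfrac12\},\qquad\Lambda_k'=\{|t|=e^{-W_k}\},$$
and two regions that overlap between them,
$$R_k=U_k\setminus A_k,\qquad P_k=\{q\in L_{k-1}:|t|\ge e^{-W_k}\}\cup A_k\cup N_k.$$
The set $R_k$ is closed in $\Omega$, with boundary $\Lambda_k$. The set $P_k$ is closed in $U_k\cup A_k\cup N_k$, with relative boundary $\Lambda_k'$.

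## 5. The set $D$ is not Stein

We work in the hypersurface $\{H=5/4\}$ and take $\nu=\frac85 2^{-k}$, so that $\nu W_k=2$ there. Fix a large $\ell$. For $k>\ell$ let $Y_k=Y_k'\cup Y_k''$, where
$$
\begin{aligned}
Y_k'&=\{H=\tfrac54\}\cap\big((R_k\setminus R_\ell)\cup\Lambda_\ell\big)\cap\big(Z\cup\{\Phi^-\le0\}\big),\\
Y_k''&=\{H=\tfrac54\}\cap P_k\cap\{|F|\le4\}.
\end{aligned}
$$

*Compactness.* Since $G>\Theta$, the inequality $\Phi^-\le0$ implies $(2+\nu)\beta\le-9$. Hence $\beta\le-3$ on $Y_k'$. On $Y_k''$ we have $|b|=O(e^{-W_k})$, and (5) gives $|S|\le5|\varepsilon_k|$ on $Y''_k\cap N_k$. So $Y_k$ is compact.

As $\ell\to\infty$, the points of level at least $\ell-1$ with $\beta\le-3$ approach $E\cap\{\beta\le-3\}$ uniformly. For large $\ell$, therefore, $D$ contains all the $Y_k$ and the compact set
$$K=\Lambda_\ell\cap\{H=\tfrac54,\ \beta\le-3\}.$$

*The hypothesis of Lemma 1.* Let $q\in Y_k\setminus K$. There are four cases.

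1. Suppose $q\in Y_k'\setminus\Lambda_k$. Consider the smooth surface germ $\{w=w(q)\}$. If $q\in Z$, this germ lies in $Y_k'$ by (3). Otherwise condition (b) holds with $\Psi=-\Phi^-$.
2. Suppose $q\in Y_k''\setminus\Lambda_k'$. The germ at $q$ of the fibre of $(w,F)$ has positive dimension and lies in $Y_k''$. So condition (a) holds.
3. Suppose $q\in Y_k'\cap\Lambda_k$. Then (4) gives $|f(q)|\le2$, so $|F(q)|<4$. Thus case 2 applies.
4. Suppose $q\in Y_k''\cap\Lambda_k'$. Then $|f(q)|\le6$. Either $b=0$, or (4) gives $\Phi^-(q)\le\log6-2<0$. Thus case 1 applies.

The set $Y_k$ contains the points of $A_k$ with $H=5/4$, $b=0$ and $\zeta=i$, since $F=0$ there. So $\bigcup Y_k$ meets infinitely many levels and is not relatively compact in $D$. By Lemma 1, $D$ is not Stein.

## 6. The set $D$ is locally Stein

Since $b$ is holomorphic on $X$, it suffices to find, around each $b_*\in\Delta$, a disc whose preimage in $D$ is Stein.

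### 6.1. The case $b_*\ne0$

Let $r=|b_*|/2$ and $V=D\cap\{|b-b_*|<r\}$. Then $Z$ meets $V$ in only finitely many levels. On each later level $j$, the psh function $G+\Theta$ is bounded and is at least $4^j$.

For a large constant $C$, the function $\max\{G+\Theta,C\}$ therefore extends by $C$ over the earlier levels to a psh function on $V$. Adding $\rho+(r-|b-b_*|)^{-1}$ gives a strictly psh exhaustion of $V$.

### 6.2. The case $b_*=0$

Let $V=D\cap\{|b|<e^{-15}\}$. The sets $V_n=V\cap D_n$ are Stein. Fix a compact set $K\subset V$, and let $Y$ be its hull in some $V_n\supset K$.

**Claim.** *There is $k_0$, depending on $K$ but not on $n$, such that $k>k_0$ and $Y\subset D_k$ imply $Y\subset D_{k-1}$.*

Descending induction then gives $Y\subset V_{k_0}$, and Lemma 3 shows that $V$ is Stein.

*Proof of the Claim.* Take $\nu=-5\cdot2^{-k}$, so that $5\le-\nu W_k\le15/2$. Take $k$ so large that $K\subset U_{k-2}$. All terms $o(1)$ below refer to $k\to\infty$ and are independent of $n$.

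By (3), the function $\psi=\max\{\Phi^+,0\}$ extends by zero across $Z$ to a continuous psh function on $U_k$. On $K\setminus Z$ we have $G\le C_K(1+|\beta|)$ and $\beta<-15$. So (2) gives
$$\Phi^+\le(2-o(1))\beta+28+o(1)<0 .$$
Thus $\psi=0$ on $K$ for large $k$.

*Step 1: $f$ is small on $Y\cap\Lambda_k'$.* Let $m$ be the maximum of $|f|$ on this set, with $m=0$ if the set is empty. Since $Y\subset D_k$, the set $Y\cap P_k$ is compact, with relative boundary in $\Lambda_k'$. Lemma 2 gives $|F|\le m+2$ on it. Hence $|f|\le m+4$ on $Y\cap\Lambda_k$.

By (4), $\psi\le\log(2m+8)$ on $Y\cap\Lambda_k$. Lemma 2 extends this bound to $Y\cap R_k$. On $\Lambda_k'$, however, (4) gives $\psi\ge\log|f|+5$. Therefore
$$e^5m\le2m+8,\qquad\text{and so}\qquad m<\tfrac1{10}.$$

*Step 2: $Y$ misses $A_k\cup N_k$.* On $\Lambda_k'\cap L_{k-1}^\pm$ we have $\zeta=\pm1+o(1)$. By Step 1, $|F\mp1|<1/5$ at the points of $Y$ in this set. Lemma 2 now gives $|F^2-1|<1/2$ on $Y\cap P_k$. In particular $\operatorname{Re}F\ne0$ there.

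So $Y\cap P_k$ splits into two compact sets
$$Y^\pm=Y\cap P_k\cap\{\pm\operatorname{Re}F>0\},\qquad\partial_YY^\pm\subset\Lambda_k'\cap L_{k-1}^\pm .$$
The function $g=(\zeta-1)/(\zeta+1)$ is holomorphic and nowhere zero near $P_k$. Apply Lemma 2 to $|g|^{\pm1}$ on $Y^\pm$. It shows that $\zeta=\pm1+o(1)$ on all of $Y^\pm$. Hence $|T|<1/4$ on $Y\cap P_k$. So $Y$ misses $A_k\cup N_k$, and $Y\subset U_k$.

*Step 3: $Y$ misses $B_{k-1}\cup L_{k-1}$.* By Step 2, the set
$$Y\cap\{q\in N_{k-1}\cup B_{k-1}\cup L_{k-1}:|S|\ge\tfrac12\}$$
is compact. It misses $K$, and its relative boundary lies in $\{|S|=\frac12\}$. By Lemma 2, $|S|\le\frac12$ on it. But $|S|>\frac12$ on $B_{k-1}\cup L_{k-1}$. Thus $Y\subset D_{k-1}$. ∎

**Proof of Theorem A.** We have shown that $D$ is locally Stein, is an increasing union of Stein open sets, and is not Stein. Some connected component of $D$ is not Stein, and it inherits the other two properties. ∎

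## 7. Proof of Theorem B

The notation of Sections 3–6 is no longer in force. We first take $n=3$.

### 7.1. A curve with triple points

Choose fourteen points $a_1,\dots,a_7,b_1,\dots,b_7\in\mathbb C$ at mutual distances greater than $10$. Put $P=\prod(\zeta-a_i)$ and $Q=\prod(\zeta-b_i)$.

The *main piece* is the total space of $\mathcal O(-50)\oplus\mathcal O(-18)$ over $\mathbb P^1$. It has fibre coordinates $(u,v)$ over $\mathbb C$ and $(\zeta^{50}u,\zeta^{18}v)$ near $\infty$. Set
$$\omega=u^7P^{49}Q,\qquad\sigma=\frac{v^2}{uPQ}.$$
Counting degrees at $\infty$ shows that $\omega$ is holomorphic everywhere, and that $\sigma$ is holomorphic where $\omega\neq0$.

Multiplying $u,v$ by nowhere vanishing functions of $\zeta$, we obtain the following coordinates.

* Over $|\zeta-a_i|<3$: the base coordinate $x=\zeta-a_i$ and fibre coordinates $(y,z)$, with $\omega=(x^7y)^7$ and $\sigma=z^2/(xy)$.
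* Over $|\zeta-b_i|<3$: the base coordinate $y=\zeta-b_i$ and fibre coordinates $(x,z)$, with $\omega=x^7y$ and $\sigma=z^2/(xy)$.

For each $i$ take also a *cap*. This is the total space of $\mathcal O(-7)\oplus\mathcal O(-2)$ over $\mathbb P^1$, with base coordinate $x$ and fibre coordinates $(y,z-x)$. The functions $x^7y$ and $x^2(z-x)$ are holomorphic on the whole cap, and are its fibre coordinates near $x=\infty$.

Restrict all pieces to thin bidisc bundles which, over the discs of radius $2$ around $a_i$, $b_i$ and $x=0$, are respectively
$$
\begin{gathered}
T_1=\{|x|<2;\ |y|,|z|<\delta\},\qquad T_2=\{|y|<2;\ |x|,|z|<\delta\},\\
T_3=\{|x|<2;\ |y|,|z-x|<\delta\}.
\end{gathered}
$$
For each $i$, identify the points of these three tubes that have equal coordinates. Call $T_1\cup T_2\cup T_3\subset\mathbb C^3$ a *junction*. We obtain a complex manifold $M$ in which the zero sections form a connected compact curve $\Gamma$.

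### 7.2. Contraction

On each junction put
$$\rho_0=\big(|xy|^2+|yz|^2+|z|^2|z-x|^2\big)e^{|x|^2+|y|^2+|z|^2}.$$
This function vanishes exactly on $\Gamma$ and is strictly psh elsewhere. Along any of the three branches, write $t$ for the base coordinate and $\xi\in\mathbb C^2$ for the fibre coordinate. Then $\rho_0\asymp|t|^2|\xi|^2$ for $|\xi|\le|t|/2$.

On a line bundle $\mathcal O(-d)$ with $r$ marked points $p_\mu$, use the squared norm
$$|u|^2(1+|\zeta|^2)^{d-5r/4}\prod_\mu|\zeta-p_\mu|^{5/2}.$$
On the main piece $r=14$ and $d\in\{50,18\}$. On a cap $r=1$ and $d\in\{7,2\}$. In all cases $d>5r/4$. So on each piece the sum $\rho_1$ of the two squared norms is strictly psh off the zero section and the marked fibres. Near those fibres $\rho_1\asymp|t|^{5/2}|\xi|^2$.

Multiply $\rho_1$ by a constant so that $\rho_1>\rho_0$ near $|t|=1$. Then choose a small $t_0>0$ so that $\rho_1<\rho_0$ near $|t|=t_0$. Both inequalities are meant for small $\xi\neq0$. Near $\Gamma$, define $\rho$ to be $\rho_0$ on the central parts of the junctions, $\max\{\rho_0,\rho_1\}$ for $t_0\le|t|\le1$, and $\rho_1$ elsewhere.

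The function $\rho$ is continuous, vanishes exactly on $\Gamma$, and is strictly psh off $\Gamma$. For small $\epsilon$, the neighbourhood $\{\rho<2\epsilon\}$ of $\Gamma$ is therefore holomorphically convex. Its Remmert reduction $X$ is a normal Stein space, obtained by collapsing $\Gamma$ to a point $p$.

### 7.3. The domain

Define *level $j$* by the condition $1<H<3$, where
$$H=-7^{-j}\log|x^7y|\ \text{ on junctions and caps},\qquad H=-7^{-j-1}\log|\omega|\ \text{ on the main piece}.$$
For small $\delta$ only positive $j$ occur. A junction of level $j$ meets the main piece of level $j-1$ along $T_2$, the main piece of level $j$ along $T_1$, and a cap of level $j$ along $T_3$. The formulas agree on these overlaps. So $H$ is a pluriharmonic function on the union $\Omega$ of all levels. Put $D=\Omega\cap\{\rho<\epsilon\}$.

Let $D_k\subset D$ consist of the junctions and caps of level at most $k$, and the main pieces of level less than $k$. Its boundary in $D$ lies at the ends $|x|=2$ of the tubes $T_1$ in the junctions of level $k$. On these tubes take the function $\max\{0,(2-|x|)^{-1}-1\}$, and extend it by zero to $D_k$. Adding
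$$\frac1{\epsilon-\rho}+\frac1{H-1}+\frac1{3-H}$$
gives a strictly psh exhaustion of $D_k$. Thus $D$ is an increasing union of Stein open sets.

### 7.4. Failure of the discrete continuity principle

Let $\Pi$ be the subset $\{H=2,\ |\sigma|\le1\}$ of the main piece, and put $\tau_j=e^{-7^j/4}$. In a junction of level $j$, the set $\Pi$ is given by
$$|x^7y|=\tau_j^8,\qquad|z|\le|xy|^{1/2}=\tau_j^4|x|^{-3}.\tag{6}$$
There $|xy|^7\le2^6\tau_j^8$. Away from the junctions, the bounds on $\omega$ and $\sigma$ force both fibre coordinates to be small. Hence the part of $\Pi$ in level $j$ approaches $\Gamma$ uniformly as $j\to\infty$.

Fix a large $\ell$, let $k>\ell$, and write $\tau=\tau_k$. Let $Y_k'$ be the closed part of $\Pi$ between the sections $|x|=\tau_\ell$ of the level $\ell$ junctions and the sections $|x|=\tau$ of the level $k$ junctions. In the caps of level $k$ let
$$Y_k''=\{H=2,\ \ \tau/4\le|x|\le\infty,\ \ |x^2(z-x)|\le3\tau^3\}.$$
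On this set $|y|\le4^7\tau$ and $|z-x|\le48\tau$, and the fibre coordinates at $x=\infty$ are also small. So for large $\ell$, each $Y_k=Y_k'\cup Y_k''$ is a compact subset of $D$.

The two parts cover each other's ends in level $k$.

* On $Y_k'\cap\{|x|=\tau\}$, (6) gives $|x^2(z-x)|\le2\tau^3$. These points lie in $Y_k''$, with $|x|>\tau/4$.
* On $Y_k''\cap\{|x|=\tau/4\}$ we have $|z|<49\tau<64\tau=\tau^4|x|^{-3}$. These points lie in $Y_k'$, with $|x|<\tau$.

Let $K$ be the compact set $\{|x|=|y|=\tau_\ell,\ |z|\le\tau_\ell\}$ in the junctions of level $\ell$. At every point of $Y_k\setminus K$, the set $Y_k$ contains the germ of a fibre of $(\omega,\sigma)$ or of $(x^7y,\,x^2(z-x))$. These fibres have positive dimension. Since $Y_k$ meets level $k$, Lemma 1 shows that $D$ is not Stein.

Replace $D$ by a non-Stein component. The point $p$ must be singular, since the union problem has a positive answer in Stein manifolds.

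### 7.5. Higher dimensions and projective manifolds

For $n>3$, add fibre coordinates $z'\in\mathbb C^{n-3}$ that transform like $z$ on the main piece and like $z-x$ on the caps. In $\rho_0$, replace $|z|^2$ by $|z|^2+|z'|^2$ throughout, including in $|yz|^2$, and replace $|z-x|^2$ by $|z-x|^2+|z'|^2$. Add the corresponding squared norms to $\rho_1$. Sections 7.2 and 7.3 are then unchanged, and we use the same sets $Y_k$ inside $\{z'=0\}$.

Finally, every isolated analytic singularity is isomorphic to a germ of an algebraic variety [A1; A2, Theorem 3.8]. Since $\epsilon$ may be arbitrarily small, we can arrange that $D$ is an open subset of the regular locus of a projective variety. Resolving the singularities of that variety embeds $D$ as an open subset of a projective manifold. ∎
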